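\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[A Strichartz estimate for large defocusing waves]{A Strichartz estimate for large defocusing waves, and polynomial bounds for the energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35L71, 35B45, 42B37}

\begin{abstract}
We show that solutions of defocusing wave equations of conformal or higher power, in dimension $n\geq 3$, obey a range of the Strichartz estimates for free waves. The constants depend neither on the size of the solution nor on the nonlinearity, and energy-supercritical powers are allowed. In three dimensions it follows that the scattering norm for the energy-critical equation grows polynomially in the energy, where the previous bound was exponential, and that a logarithmically supercritical equation is globally regular without any symmetry assumption.
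\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $n\geq 3$ and a finite-dimensional real Hilbert space $H$, and put $2^*:=\frac{2n}{n-2}$. A $C^1$ function $F:H\to[0,\infty)$, with gradient $F'$, will be called \emph{repulsive} if
\begin{equation}\label{repulsive}
v\cdot F'(v)\geq \frac{2(n+1)}{n-1}F(v)\qquad\text{for all }v\in H.
\end{equation}
The model is $F(v)=|v|^{p+1}/(p+1)$ with $p\geq\frac{n+3}{n-1}$. We impose no upper bound on the growth of $F$.

By a \emph{defocusing wave} on a time interval $I$ we mean a $C^2$ solution $u:I\times\R^n\to H$ of
\begin{equation}\label{nlw}
u_{tt}-\Delta u+F'(u)=0,
\end{equation}
with $F$ repulsive, such that $u(t)\in L^{2^*}(\R^n)$ for each $t$ and such that the \emph{energy}
$$E(u):=\sup_{t\in I}\int_{\R^n}e(t,x)\,dx,\qquad e:=\tfrac12|u_t|^2+\tfrac12|\nabla u|^2+F(u),$$
is finite. The integral is in fact independent of $t$.

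Our main result is that such waves obey linear Strichartz estimates, however large they are.

\begin{theorem}\label{main}
There is an exponent $q_0=q_0(n)<\infty$ with the following property. If $q_0\leq q<\infty$ and $\frac1q+\frac nr=\frac{n-2}2$, then every defocusing wave satisfies
\begin{equation}\label{est}
\|u\|_{L^q_tL^r_x(I\times\R^n)}\leq C(n,q)\,E(u)^{1/2}.
\end{equation}
\end{theorem}

The constant is independent of $F$, $H$ and $I$. For $F=0$ this is a Strichartz estimate \cite{gv}, and for $q=\infty$ it is the Sobolev inequality. For finite $q$ we know of no earlier estimate of this form for large non-radial waves. Both the relation between $q$ and $r$ and the power of $E(u)$ are forced, because the class of defocusing waves is invariant under dilations and under multiplication by constants.

The theorem has two consequences in three dimensions.

\begin{corollary}\label{critical}
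There is an absolute constant $C$ such that the global solution of
\begin{equation}\label{quintic}
u_{tt}-\Delta u+u^5=0
\end{equation}
with data in $\dot H^1(\R^3)\times L^2(\R^3)$ of energy $E$ satisfies
$$\|u\|_{L^4_tL^{12}_x(\R^{1+3})}+\|u\|_{L^5_tL^{10}_x(\R^{1+3})}\leq CE^{1/2}(1+E)^C.$$
\end{corollary}

\begin{corollary}\label{super}
There is an absolute constant $c_0>0$ such that, for $0<c<c_0$, the equation
\begin{equation}\label{log}
u_{tt}-\Delta u+u^5\log^c(2+u^2)=0
\end{equation}
on $\R^{1+3}$ has a global smooth solution for all smooth data. If the data are compactly supported, then the solution is bounded and scatters in the energy norm.
\end{corollary}

Global regularity for \eqref{quintic} is due to Struwe \cite{struwe} for radial data and to Grillakis \cite{grillakis} in general. The energy class solutions in Corollary \ref{critical} are those of Shatah and Struwe \cite{ss}. For radial data, the Morawetz and radial Sobolev inequalities give a spacetime bound that is polynomial in $E$; see Ginibre, Soffer and Velo \cite{gsv}. Without symmetry, bounds depending only on $E$ were obtained by Bahouri and G\'erard \cite{bg} and by Nakanishi \cite{nak-kg}. To our knowledge the best previous bound for the $L^4_tL^{12}_x$ norm is Tao's $C(1+E)^{CE^{105/2}}$ \cite{tao-bounds}. Polynomial growth is the most one can ask for, as one sees by placing many copies of a fixed datum far apart.

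For radial data, Tao \cite{tao-log} proved global regularity for \eqref{log} with $c=1$. For general data, Roy \cite{roy} treated the nonlinearity $u^5\log^c\log(10+u^2)$ with $c$ small; the second logarithm there reflects the exponential in \cite{tao-bounds}. Corollary \ref{super} removes it. No argument that uses only the structure \eqref{repulsive} can reach a supercritical power, since for every $p>5$ there is a smooth repulsive potential of growth $|v|^{p+1}$ for which some solution on $\R^{1+3}$ blows up \cite{tao-blowup}. Theorem \ref{main} applies to those solutions too, up to the blowup time.

The exponent $q_0$ given by the proof is effective but very large, and $c_0$ is correspondingly small. In particular we do not obtain the whole Strichartz range, nor the case $c=1$ of \eqref{log}.

Our starting point is the proof of the endpoint bilinear cone estimate in \cite{tao-cone}. There a scale-invariant estimate for free waves is proved by an induction which sets concentration of energy against energy estimates on light cones, and Lorentz transformations are then used to handle nearly parallel interactions. Estimates of that kind are meant for use on nonlinear waves, but they reach them only through perturbation theory. Here we run an induction with similar ingredients directly on the nonlinear wave. Neither Fourier analysis nor superposition is available, and we use only conservation laws and Lorentz invariance.

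In outline, the proof is as follows. It is enough to bound the number of spacetime cubes on which $u$ has a given scale-invariant amplitude $\eta$ by a power of $E(u)/\eta^2$. By energy flux we may assume that the cubes lie along one causal curve. Seen from a point of that curve, the conformal energy is small at all but a bounded number of dyadic distances. On its own this gives only an exponential count. But at a distance where the conformal energy is small, the solution is small well inside the light cone, and near the cone it is an almost parallel beam, whose energy can be \emph{reduced by a Lorentz boost}. That part of the curve is therefore covered by a controlled number of regions, each of which has a small fraction of the original energy in a suitable frame. So the energy is divided by a constant at each step of the induction, at a bounded cost, and the count is polynomial.

Several ingredients are borrowed. Induction on energy, and the selection of a point from which concentration is visible at many scales, go back to Bourgain \cite{bourgain}; see also \cite{nak-kg,tao-bounds}. Lemma \ref{morawetz} is a local version of estimates of Nakanishi \cite{nak-wave}, and we derive it from Morawetz's conformal identity \cite{morawetz}. Section \ref{curve-sec} is a continuous form of Mirsky's theorem on partially ordered sets \cite{mirsky}. The new ingredients are Proposition \ref{boost} and the induction built on it.

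The argument is presented from the top down. Section \ref{top-sec} deduces Theorem \ref{main} from two counting propositions. Sections \ref{prop-sec}--\ref{chain-sec} reduce these to Lemma \ref{morawetz} and Proposition \ref{boost}, which are proved in Sections \ref{cone-sec} and \ref{boost-sec}. The corollaries are proved in Section \ref{final}.

\section{Some notation}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$, where $C$ depends only on $n$ and, in Sections \ref{top-sec} and \ref{final}, on $q$. Points of spacetime are written $z=(t,x)$, and $\partial u:=(u_t,\nabla u)$. We put
$$\theta:=\frac{2}{2^*}=1-\frac2n.$$

By monotone convergence it suffices to prove Theorem \ref{main} for compact $I$. After a translation and a dilation, which multiplies $F$ by a constant, we may take $I=[0,1]$. Until Section \ref{final} we fix a defocusing wave $u$ on $[0,1]$ and write $E:=E(u)$.

We write $(t,x)\preceq(t',x')$ if $|x'-x|\leq t'-t$. Two points are \emph{causally related} if one precedes the other in this sense. A \emph{frame} is a system of coordinates obtained from the original one by a translation and a Lorentz transformation that preserves the direction of time. The equation \eqref{nlw}, the order $\preceq$ and Lebesgue measure are the same in all frames.

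A \emph{cylinder} consists of a frame and a radius $R>0$ for which the set
$$Z=\{|t|\leq R,\ |x|\leq100nR\}$$
lies in the domain of $u$. Its \emph{core} and its \emph{local energy} are
$$Z_*:=\{|t|\leq R,\ |x|\leq nR\},\qquad \Ecal(Z):=\frac1R\int_Z\Big(e+\frac{|u|^2}{R^2}\Big)\,dz.$$
Whenever a cylinder is under discussion, all coordinates, Euclidean distances and diameters, and the density $e$, are those of its frame. We let $\gamma(Z)\geq1$ be the Lorentz factor of this frame relative to the original one. A further boost of rapidity $s\geq0$ multiplies the Lorentz factor by at most $\exp(s)$.

The word \emph{cube} always means a closed dyadic cube $Q\subset[0,1]\times\R^n$ in the original coordinates. If $\ell_Q$ is its side-length, its \emph{amplitude} is
$$a(Q):=\Big(\ell_Q^{-3}\int_Q|u|^2\,dz\Big)^{1/2}.$$
The H\"older and Sobolev inequalities give
\begin{equation}\label{holder}
a(Q)^{2^*}\leq\frac1{\ell_Q}\int_Q|u|^{2^*}\,dz\lesssim E^{2^*/2}.
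\end{equation}
A \emph{chain} is a finite set $\Ccal$ of distinct cubes, together with \emph{marked points} $z_Q=(t_Q,x_Q)\in Q$, any two of which are causally related. The cubes of a chain may be nested, and marked points may coincide.

Finally, with $\rho:=|x|$, we use the vector fields
$$S:=t\partial_t+\rho\partial_\rho,\quad B_j:=t\partial_j+x_j\partial_t,\quad B_\rho:=t\partial_\rho+\rho\partial_t,\quad O_{ij}:=x_i\partial_j-x_j\partial_i.$$
Writing $\nabla_{\rm ang}$ for the angular part of the gradient, we set
\begin{equation}\label{gamma}
\begin{split}
|\Gamma u|^2&:=|Su|^2+\sum_j|B_ju|^2+\sum_{i<j}|O_{ij}u|^2\\
&\phantom{:}=|Su|^2+|B_\rho u|^2+(t^2+\rho^2)|\nabla_{\rm ang}u|^2.
\end{split}
\end{equation}
The same expression with the origin moved to $z_0$ is denoted $|\Gamma_{z_0}u|^2$.

\section{The top-level proof of Theorem \ref{main}}\label{top-sec}

The first of the two counting propositions, proved in Section \ref{curve-sec}, reduces arbitrary families of cubes to chains.

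\begin{proposition}\label{curve}
Let $Z$ be a cylinder whose frame is a translate of the original one. Let $\Qcal$ be a finite set of cubes in $Z_*$, no more than $J$ of which can be made into a chain. Then
$$\sum_{Q\in\Qcal}a(Q)^{2^*}\lesssim J\,\Ecal(Z)^{2^*/2}.$$
\end{proposition}

The second, proved in Section \ref{chain-sec}, bounds the length of a chain. We apply it only with $\gamma(Z)=1$, but the induction requires general frames.

\begin{proposition}\label{chain}
There is an exponent $\alpha=\alpha(n)>0$ with the following property. Let $Z$ be a cylinder and $\eta>0$. If $\Ccal$ is a chain of cubes in $Z_*$, each of amplitude at least $\eta$, then
$$\#\Ccal\lesssim\gamma(Z)^3\Big(\frac{\gamma(Z)^\theta\Ecal(Z)}{\eta^2}\Big)^\alpha.$$
\end{proposition}

We now deduce Theorem \ref{main}. Each unit cube $Q_0$ lies in the core of the concentric, unboosted cylinder $Z_{Q_0}$ of radius $1/2$. These cylinders have bounded overlap, so the H\"older and Sobolev inequalities give
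$$\sum_{Q_0}\Ecal(Z_{Q_0})^{2^*/2}\lesssim E^{2^*/2}.$$
Put $\beta:=\alpha+2^*/2$. By the two propositions, $Q_0$ contains $O((\Ecal(Z_{Q_0})/\eta^2)^\beta)$ cubes of amplitude at least $\eta$. Summing over $Q_0$, we obtain
$$\#\{Q:a(Q)\geq\eta\}\lesssim(E/\eta^2)^\beta.$$
All amplitudes are $O(E^{1/2})$ by \eqref{holder}. A dyadic summation in $\eta$ therefore gives, for each fixed $m>4\beta$,
\begin{equation}\label{sum}
\sum_Qa(Q)^{m/2}\lesssim E^{m/4}.
\end{equation}

Given $q$, set $m:=2(q+1)/n$ and $\sigma:=\frac{n-2}2-\frac1m$. We choose $q_0$ so that $m>4\beta$ and $\sigma>0$ whenever $q\geq q_0$. One checks that
\begin{equation}\label{exponents}
q=m(1+\sigma),\qquad r=\frac{2(1+\sigma)}\sigma.
\end{equation}
Define
$$\Lambda(t):=\sup_{x\in\R^n,\ \lambda>0}\lambda^{\sigma-n}\int_{|y-x|\leq\lambda}|u(t,y)|\,dy.$$
By the Sobolev inequality, the radii $\lambda\geq1$ contribute $O(E^{1/2})$. A ball of radius $\lambda<1$ is covered by the time $t$ slices $Q^t$ of $O(1)$ cubes with $\ell_Q\sim\lambda$. On such a slice, the fundamental theorem of calculus and \eqref{holder} give
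$$\int_{Q^t}|u(t)|^2\,dx\leq\frac1{\ell_Q}\|u\|_{L^2(Q)}^2+2\|u\|_{L^2(Q)}\|u_t\|_{L^2(Q)}\lesssim\ell_Q^2\,a(Q)E^{1/2}.$$
Hence, by Cauchy--Schwarz,
$$\Lambda(t)^m\lesssim E^{m/2}+E^{m/4}\sum_{Q:\,Q^t\neq\emptyset}\ell_Q^{-1}a(Q)^{m/2}.$$
Integrating and using \eqref{sum}, we find
\begin{equation}\label{Lambda}
\int_0^1\Lambda(t)^m\,dt\lesssim E^{m/2}.
\end{equation}

We finish with Hedberg's argument \cite{hedberg}. Let $\mathcal M$ be the Hardy--Littlewood maximal operator on $\R^n$. Comparing $u(t,x)$ with its mean on a ball of radius $\lambda$ gives
$$|u(t,x)|\lesssim\lambda\,\mathcal M|\nabla u(t)|(x)+\lambda^{-\sigma}\Lambda(t).$$
Optimizing in $\lambda$, we get $|u|^r\lesssim(\mathcal M|\nabla u|)^2\Lambda^{2/\sigma}$. By the maximal theorem and \eqref{exponents},
$$\|u(t)\|_{L^r}^q\lesssim E^{m\sigma/2}\Lambda(t)^m.$$
Together with \eqref{Lambda} this proves \eqref{est}. \qed

\section{The main proposition}\label{prop-sec}

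Let $Z$ be a cylinder of radius $R$. For a vertex $z_0=(t_0,x_0)\in Z_*$, a sign $\pm$ and a length $L>0$ with $|t_0\pm4L|\leq R$, define the \emph{shell}
$$\Omega=\Omega(z_0,\pm,L):=\{L/2\leq\pm(t-t_0)\leq4L,\ |x-x_0|\leq2|t-t_0|\}\subset Z.$$
If $\Ecal(Z)>0$, the \emph{weight} of the shell is
$$\eps(\Omega):=\frac1{\Ecal(Z)L^3}\int_\Omega\big(|\Gamma_{z_0}u|^2+|u|^2+L^2F(u)\big)\,dz.$$
Most shells with a given vertex have small weight:

\begin{lemma}\label{morawetz}
For each $z_0\in Z_*$ we have
\begin{equation}\label{hardy}
\int_{Z_*}\frac{|u|^2}{|z-z_0|^3}\,dz\lesssim\Ecal(Z).
\end{equation}
If $\Omega_1,\Omega_2,\dots$ are shells with vertex $z_0$ whose lengths differ pairwise by factors of at least $2$, then
\begin{equation}\label{weights}
\sum_j\eps(\Omega_j)\lesssim1.
\end{equation}
\end{lemma}

This lemma is the only place where \eqref{repulsive} is used. The main proposition says that a chain which crosses a shell of small weight can be covered by a few cylinders of much smaller local energy.

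\begin{proposition}\label{boost}
There are constants $C_1\geq1$ and $\delta_1>0$, depending only on $n$, with the following property. Let $0<\delta\leq\delta_1$, and let $\Omega(z_0,\pm,L)$ be a shell in $Z$ of weight at most $\delta^{10}$. Let $\Gcal$ be a chain whose marked points are causally related to $z_0$, and suppose that
$$L\leq\pm(t_Q-t_0)\leq2L,\qquad\diam Q\leq\delta^4L\qquad\text{for all }Q\in\Gcal.$$
Then $\Gcal$ can be partitioned into at most $C_1\delta^{-3}$ chains, each of which has all its cubes in the core of a cylinder $Z'$ with
\begin{equation}\label{gain}
\Ecal(Z')\leq C_1\delta\,\Ecal(Z),\qquad\gamma(Z')\leq\delta^{-1}\gamma(Z).
\end{equation}
\end{proposition}

Since $\theta<1$, the quantity $\gamma^\theta\Ecal$ in Proposition \ref{chain} decreases when $Z$ is replaced by $Z'$ and $\delta$ is small.

\section{Energy estimates}

We first record the energy flux inequality in the form we need.

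\begin{lemma}\label{flux}
Let $Z$ be a cylinder of radius $R$, let $\phi:\R^n\to[-R,R]$ be $1$-Lipschitz, and put $g(x):=u(\phi(x),x)$ on the disk $D:=\{|x|\leq50nR\}$. Then for $|x_0|\leq nR$,
\begin{equation}\label{graph}
\|g\|_{L^{2^*}(D)}^2+\int_D\frac{|g|^2}{|x-x_0|^2}\,dx\lesssim\Ecal(Z).
\end{equation}
If $\phi$ is $\frac12$-Lipschitz, then also
\begin{equation}\label{spacelike}
\int_De(\phi(x),x)\,dx\lesssim\Ecal(Z).
\end{equation}
\end{lemma}

\begin{proof}
Let $V_j:=u_t\cdot\partial_ju$, so that $\partial_te=\nabla\cdot V$ and $|V|\leq e$. Let $0\leq\psi\leq1$ be a cutoff which equals $1$ on $D$, is supported in $|x|<100nR$, and satisfies $|\nabla\psi|\lesssim1/R$. Multiply the conservation law by $\psi(x)$ and integrate between $t=s$ and $t=\phi(x)$. This gives
$$\int\psi\,(e+V\cdot\nabla\phi)\big|_{t=\phi(x)}\,dx=\int\psi\,e(s,x)\,dx-\int\!\!\int_s^{\phi(x)}V\cdot\nabla\psi\,dt\,dx.$$
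On averaging over $|s|\leq R$, we see that the left side is $O(\Ecal(Z))$. On the graph we have
$$e+V\cdot\nabla\phi=\tfrac12|\nabla g|^2+\tfrac12(1-|\nabla\phi|^2)|u_t|^2+F(u).$$
This is at least $\frac12|\nabla g|^2$. If $|\nabla\phi|\leq\frac12$ it is also at least $e/2$, which proves \eqref{spacelike}.

Next, $|g(x)|^2\leq2|u(s,x)|^2+4R\int_{-R}^R|u_t(t,x)|^2\,dt$. Averaging over $s$ again, we conclude that
$$\int_D\big(|\nabla g|^2+R^{-2}|g|^2\big)\,dx\lesssim\Ecal(Z).$$
The Sobolev and Hardy inequalities on $D$ now give \eqref{graph}.
\end{proof}

The next estimate will start the induction.

\begin{lemma}\label{base}
There is a constant $C_0=C_0(n)$ such that, for every cylinder $Z$ and every cube $Q\subset Z_*$,
$$\diam Q\lesssim\gamma(Z)\ell_Q,\qquad a(Q)^2\leq C_0\,\gamma(Z)^\theta\Ecal(Z).$$
\end{lemma}

\begin{proof}
The change of frame has Lipschitz constant $O(\gamma(Z))$, which gives the first claim. In particular, $Q$ lasts for a time $O(\gamma(Z)\ell_Q)$ in the frame of $Z$. Applying \eqref{graph} with constant $\phi$, we obtain
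$$\int_Q|u|^{2^*}\,dz\lesssim\gamma(Z)\ell_Q\,\Ecal(Z)^{2^*/2}.$$
The second claim follows from \eqref{holder}.
\end{proof}

\section{Proof of Proposition \ref{curve}}\label{curve-sec}

Let $w:=\sum_{Q\in\Qcal}\ell_Q^{-1}\mathbf 1_Q$. For $|t|\leq R$ and $x\in\R^n$, define
$$\tau(t,x):=\sup_y\int_{-R}^tw(t',y(t'))\,dt',$$
where $y$ ranges over the $1$-Lipschitz paths $[-R,t]\to\R^n$ with $y(t)=x$. The cubes met by the graph of $y$ form a chain, and each contributes at most $1$ to the integral. Hence $0\leq\tau\leq J$. Extending paths by line segments shows that $\tau(z)\leq\tau(z')$ whenever $z\preceq z'$, and that
\begin{equation}\label{tau}
\tau(t_2,x)-\tau(t_1,x)\geq\int_{t_1}^{t_2}w(t,x)\,dt\qquad(t_1\leq t_2).
\end{equation}

For $0\leq s\leq J$, put
$$\phi_s(x):=\sup\{t\in[-R,R]:\tau(t,x)\leq s\}.$$
The monotonicity of $\tau$ with respect to $\preceq$ gives $\phi_s(x')\geq\phi_s(x)-|x-x'|$, so $\phi_s$ is $1$-Lipschitz.

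Fix $x$. If $\tau(t_1,x)\leq s<\tau(t_2,x)$, then $t_1\leq\phi_s(x)\leq t_2$. By \eqref{tau}, the image of Lebesgue measure on $[0,J]$ under $s\mapsto\phi_s(x)$ therefore dominates the measure $w(t,x)\,dt$. From \eqref{holder} and \eqref{graph} we conclude that
\begin{align*}
\sum_{Q\in\Qcal}a(Q)^{2^*}\leq\int_{Z_*}w|u|^{2^*}\,dz
&\leq\int_0^J\!\int_{|x|\leq nR}|u(\phi_s(x),x)|^{2^*}\,dx\,ds\\
&\lesssim J\,\Ecal(Z)^{2^*/2}.
\end{align*}
\qed

\section{Proof of Proposition \ref{chain}}\label{chain-sec}

We shall need the following pigeonhole lemma, which is proved in the Appendix.

\begin{lemma}\label{lacunary}
Let $M\geq1$ be an integer and $k:=2\cdot100^{2M}$. Any set of $k$ real numbers contains elements $s,s_1,\dots,s_M$ such that the differences $s_m-s$ are non-zero and have the same sign, and $|s_{m+1}-s|\leq|s_m-s|/20$ for $1\leq m<M$.
\end{lemma}

Fix $\eta$. For each cylinder put
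$$X(Z):=C_0\,\gamma(Z)^\theta\Ecal(Z)/\eta^2.$$
We show that every chain as in Proposition \ref{chain} satisfies
\begin{equation}\label{goal}
\#\Ccal\leq A\,\gamma(Z)^3X(Z)^\alpha,
\end{equation}
where $A\geq1$ and $\alpha\geq16n$ are chosen at the end. \emph{Implicit constants in this section do not depend on $A$ or $\alpha$.}

If $X(Z)<1$, then $\Ccal$ is empty by Lemma \ref{base}. So let $X:=X(Z)\geq1$ and $\gamma:=\gamma(Z)$. By induction on $\lfloor\log_4X\rfloor$, we may assume that \eqref{goal} holds for all cylinders $Z'$ with $X(Z')\leq X/4$.

Fix $\delta_0=\delta_0(n)\in(0,\delta_1]$ with $\delta_0^{1/n}\leq\min(C_1^{-1},\frac14)$, and set
$$\delta_*:=\delta_0X^{-n},\qquad\kappa:=C_1\delta_0^{\alpha/n-16}.$$
Note that $\kappa\to0$ as $\alpha\to\infty$.

\medskip
\noindent\textbf{Step 1: light shells.} Call a shell \emph{light} if its weight is at most $\delta_0^{10}$. Let $z_0$ be a marked point of $\Ccal$. Say that $\Gcal\subset\Ccal$ \emph{fits} the shell $\Omega=\Omega(z_0,\pm,L)$ if
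$$L\leq\pm(t_Q-t_0)\leq2L,\qquad\diam Q\leq\delta_*^4L\qquad\text{for all }Q\in\Gcal.$$
We claim that if $\Gcal$ fits a light shell $\Omega$, then
\begin{equation}\label{light}
\#\Gcal\leq\kappa\,\eps(\Omega)\,A\gamma^3X^\alpha.
\end{equation}

To see this, apply Proposition \ref{boost} with $\delta:=\max(\eps(\Omega)^{1/10},\delta_*)\leq\delta_0$. By \eqref{gain}, the resulting cylinders satisfy
$$X(Z')\leq C_1\delta^{2/n}X\leq\delta^{1/n}X\leq X/4.$$
If $\delta=\delta_*$, then $X(Z')\leq\delta_0^{1/n}<1$, so $\Gcal$ is empty. Otherwise $\delta^{10}=\eps(\Omega)$, and the induction hypothesis gives
$$\#\Gcal\leq C_1\delta^{-3}\cdot A(\gamma/\delta)^3\delta^{\alpha/n}X^\alpha=C_1\delta^{\alpha/n-16}\,\eps(\Omega)\,A\gamma^3X^\alpha.$$
This proves \eqref{light}.

\medskip
\noindent\textbf{Step 2: coarse cubes.} Call $Q\in\Ccal$ \emph{coarse} for the marked point $z_0$ if
$$\diam Q>\tfrac12\delta_*^4|t_Q-t_0|.$$
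Since $z_Q$ and $z_0$ are causally related, $|z_Q-z_0|\leq\sqrt2\,|t_Q-t_0|$. By Lemma \ref{base}, every point $z$ of a coarse cube thus satisfies $\ell_Q\gtrsim\delta_*^4\gamma^{-1}|z-z_0|$. Almost every $z$ lies in at most one cube of each side-length, so summing a geometric series gives
$$\sum_{Q\text{ coarse}}\ell_Q^{-3}\mathbf 1_Q(z)\lesssim\delta_*^{-12}\gamma^3|z-z_0|^{-3}.$$
Integrate this against $|u|^2$ and use \eqref{hardy}. Each cube contributes at least $\eta^2$, and hence
\begin{equation}\label{coarse}
\#\{Q\in\Ccal:Q\text{ is coarse for }z_0\}\lesssim\gamma^3X^{12n+1}.
\end{equation}

\medskip
\noindent\textbf{Step 3: blocks and groups.} Let $C_2$ be the constant in \eqref{weights}. Fix an integer $M=M(n)\geq2+C_2\delta_0^{-10}$, and let $k$ be as in Lemma \ref{lacunary}. We shall take $A\geq k$, so we may assume that $\#\Ccal\geq k$.

List $\Ccal$ in order of increasing $t_Q$, and cut the list into $k$ consecutive \emph{blocks}, each with at least $\#\Ccal/2k$ cubes. Consider the $i$-th block. Let $z_i^-$, $z_i^+$ be its first and last marked points, with times $t_i^-\leq t_i^+$, and discard the cubes which are coarse for either point. The remaining cubes have $t_i^-<t_Q<t_i^+$.

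Sort the remaining cubes into \emph{groups}, according to which of $t_i^\pm$ is nearer to $t_Q$ (ties being broken arbitrarily), and according to the length
$$L=2^{-j}(t_i^+-t_i^-),\qquad j\geq2,$$
for which the distance to that endpoint lies in $(L,2L]$. A group of length $L$ has the following properties.
\begin{itemize}
\item[(a)] It fits $\Omega(z_i^-,+,L)$ or $\Omega(z_i^+,-,L)$. These shells are defined because $4L\leq t_i^+-t_i^-$.
\item[(b)] Its times $t_Q$ lie in an interval of length $L$, at distance at least $L$ from the complement of $(t_i^-,t_i^+)$.
\end{itemize}

By \eqref{weights} and \eqref{light}, the groups whose shells are light contain $O(\kappa A\gamma^3X^\alpha)$ cubes in total. By \eqref{weights} again, there are only $O(1)$ other groups. Let $\Gcal_i$ be a largest group of the $i$-th block, or the empty set if no cubes remain. Using \eqref{coarse}, we obtain
\begin{equation}\label{block}
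\#\Ccal\lesssim\gamma^3X^{12n+1}+\kappa A\gamma^3X^\alpha+\#\Gcal_i\qquad\text{for each }1\leq i\leq k.
\end{equation}

\medskip
\noindent\textbf{Step 4: changing the vertex.} We claim that for some $i$,
\begin{equation}\label{some}
\#\Gcal_i\leq\kappa A\gamma^3X^\alpha.
\end{equation}
We may assume that no $\Gcal_i$ is empty. Choose one marked point from each $\Gcal_i$. Their times lie in the disjoint intervals $(t_i^-,t_i^+)$, so they are distinct, and we apply Lemma \ref{lacunary} to them. Let $z_0$ be the chosen point with time $s$, let $\Gcal^{(m)}$ be the group corresponding to $s_m$, and let $\pm$ be the common sign of the $s_m-s$. Put
$$L_m:=\min_{Q\in\Gcal^{(m)}}|t_Q-s|.$$
By (b), $L_m$ is at least the length of the group $\Gcal^{(m)}$. Hence
$$L_m\leq\pm(t_Q-s)\leq2L_m,\qquad\diam Q\leq\delta_*^4L_m\qquad\text{for all }Q\in\Gcal^{(m)}.$$
In particular $L_m\leq|s_m-s|\leq2L_m$, so $L_{m+1}\leq L_m/10$.

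For $m\geq2$ we have $4L_m\leq|s_1-s|$. The shell $\Omega(z_0,\pm,L_m)$ is therefore defined, and $\Gcal^{(m)}$ fits it. These $M-1$ shells have total weight at most $C_2$, so one of them is light. Now \eqref{some} follows from \eqref{light}.

\medskip
Combining \eqref{block} and \eqref{some}, and recalling that $X\geq1$ and $\alpha\geq12n+1$, we find
$$\#\Ccal\leq C_3(1+\kappa A)\gamma^3X^\alpha$$
for some $C_3=C_3(n)$. Choose $\alpha$ so large that $C_3\kappa\leq\frac12$, and put $A:=\max(k,2C_3)$. Then \eqref{goal} holds, and the induction is complete. \qed

\section{Energy estimates near light cones}\label{cone-sec}

In this section we prove Lemma \ref{morawetz}. Write $\Ecal:=\Ecal(Z)$, and move the origin to $z_0$. The time interval of $Z$ becomes an interval $I_Z\ni0$ of length $2R$. It suffices to show that
\begin{align}
\int_{I_Z}\int_{2|t|\leq\rho\leq10nR}\Big(\frac e\rho+\frac{|u|^2}{\rho^3}\Big)\,dx\,dt&\lesssim\Ecal,\label{outer}\\
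\int_{I_Z}\int_{\rho\leq2|t|}\frac{|\Gamma u|^2+|u|^2+t^2F(u)}{|t|^3}\,dx\,dt&\lesssim\Ecal.\label{inner}
\end{align}
Indeed, the two regions cover $Z_*$, which gives \eqref{hardy}. The shells in \eqref{weights} have bounded overlap, so \eqref{weights} follows from \eqref{inner}.

To prove \eqref{outer}, let $|b|\leq\frac12$ and let $\phi_b(x)$ be the point of $I_Z$ nearest to $b|x|$. This function is $\frac12$-Lipschitz, so Lemma \ref{flux} gives
$$\int_{\rho\leq10nR}\big(e+\rho^{-2}|u|^2\big)(\phi_b(x),x)\,dx\lesssim\Ecal.$$
Keep only those $x$ with $b\rho\in I_Z$, integrate in $b$, and substitute $t=b\rho$. This yields \eqref{outer}.

For \eqref{inner} it suffices, by time reversal, to treat the positive part $(0,T]$ of $I_Z$. Define
$$W(t):=\frac1{t^3}\int_{2t\leq\rho\leq3t}\big(t^2e+|u|^2\big)\,dx.$$
By \eqref{outer} we have $\int_0^TW\,dt\lesssim\Ecal$. Let
\begin{align*}
Ku&:=(t^2+\rho^2)u_t+2t\rho\,\partial_\rho u+(n-1)tu,\\
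P[u]&:=\tfrac12|\Gamma u|^2+(n-1)t\,u\cdot u_t-\tfrac{n-1}2|u|^2,\\
h&:=P[u]+(t^2+\rho^2)F(u),\\
Y_j&:=-Ku\cdot\partial_ju-tx_j\big(|u_t|^2-|\nabla u|^2-2F(u)\big).
\end{align*}
Taking the inner product of \eqref{nlw} with $Ku$ gives the conformal identity
$$\partial_th+\nabla\cdot Y=-t\big((n-1)u\cdot F'(u)-2(n+1)F(u)\big).$$
By \eqref{repulsive}, the right side is non-positive.

Let $\chi(t,x):=\chi_0(x/t)$, where $\chi_0$ is a smooth cutoff which equals $1$ on $|y|\leq2$ and vanishes on $|y|\geq3$. On $\rho\leq3t$ we have $|h|+|Y|\lesssim t^2e+|u|^2$. Also $\int\chi^2h\,dx\to0$ as $t\to0$. Multiplying the identity by $\chi^2$ and integrating, we therefore get
$$\int\chi^2h(t)\,dx\leq C\int_0^ts^2W(s)\,ds.$$
Put $v:=\chi u$. The difference $P[v]-\chi^2P[u]$ is supported in $2t\leq\rho\leq3t$, and is $O(t^2e+|u|^2)$ there. Hence
\begin{equation}\label{conformal}
\int P[v](t)\,dx+\int_{\rho\leq2t}t^2F(u)\,dx\leq Ct^3W(t)+C\int_0^ts^2W(s)\,ds.
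\end{equation}

It remains to use the coercivity of the conformal energy. This is classical, but we include the short proof. Integration by parts gives the two formulae
$$\int t\,v\cdot v_t\,dx=\int\Big(v\cdot Sv+\frac n2|v|^2\Big)dx=\int\Big(\frac t\rho\,v\cdot B_\rho v+\frac{n-2}2\,\frac{t^2}{\rho^2}|v|^2\Big)dx.$$
Write $n-1=\frac32+\nu$, so that $\nu=n-\frac52>0$. Use the first formula with coefficient $\frac32$ and the second with coefficient $\nu$, and complete the squares in \eqref{gamma}. We find that $2\int P[v]\,dx$ equals
$$\int\Big(\big|Sv+\tfrac32v\big|^2+\Big|B_\rho v+\nu\frac t\rho v\Big|^2+(t^2+\rho^2)|\nabla_{\rm ang}v|^2+\frac\nu2\,\frac{t^2+\rho^2}{\rho^2}|v|^2\Big)dx.$$
Consequently
$$\int P[v]\,dx\gtrsim\int\big(|\Gamma v|^2+|v|^2\big)\,dx\geq\int_{\rho\leq2t}\big(|\Gamma u|^2+|u|^2\big)\,dx.$$
Insert this in \eqref{conformal}, divide by $t^3$, and integrate over $(0,T]$. Since
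$$\int_0^Tt^{-3}\int_0^ts^2W(s)\,ds\,dt\leq\frac12\int_0^TW(s)\,ds,$$
we obtain \eqref{inner}. \qed

\section{Proof of Proposition \ref{boost}}\label{boost-sec}

Write $\Ecal:=\Ecal(Z)$ and $c:=(1000n)^{-1}$. By translation and time reversal we may assume that $z_0=0$ and that the sign is $+$. The marked points then satisfy $|x_Q|\leq t_Q$ and $L\leq t_Q\leq2L$. The hypothesis on the weight, and \eqref{spacelike} with constant $\phi$, give
\begin{equation}\label{shell}
\int_\Omega\big(|\Gamma u|^2+|u|^2+L^2F(u)\big)\,dz\leq\delta^{10}L^3\Ecal,\qquad\int_\Omega|\partial u|^2\,dz\lesssim L\Ecal.
\end{equation}
Call $Q\in\Gcal$ \emph{deep} if $t_Q-|x_Q|\geq\delta^3L$, and \emph{shallow} otherwise. Throughout, $\delta$ is small depending on $n$.

\medskip
\noindent\textbf{Deep cubes.} Put $R':=c\delta^3L$, and partition $[L,2L]$ into $O(\delta^{-3})$ intervals of length at most $R'/2$. Consider the deep cubes with $t_Q$ in one of these intervals. Let $Z'$ be the cylinder of radius $R'$ centered at one of their marked points, with axes parallel to those of $Z$. The marked points are causally related and $\diam Q\leq\delta^4L\leq R'/2$, so all these cubes lie in $Z'_*$.

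We have $Z'\subset\Omega$, and $t-\rho\geq\delta^3L/2$ on $Z'$. From \eqref{gamma} and the identities
$$(t\pm\rho)(\partial_t\pm\partial_\rho)=S\pm B_\rho$$
we get $R'|\partial u|\lesssim|\Gamma u|$ on $Z'$. By \eqref{shell},
$$\Ecal(Z')\lesssim(R')^{-3}\delta^{10}L^3\Ecal\lesssim\delta\Ecal.$$
Since $\gamma(Z')=\gamma(Z)$, this gives \eqref{gain}.

\medskip
\noindent\textbf{Shallow cubes.} Partition $[L,2L]$ into $O(1)$ intervals of length at most $cL/4$. Consider the shallow cubes with $t_Q$ in one of these intervals. We shall place them all in the core of a single boosted cylinder.

Let $z'=(t',x')$ be the earliest of their marked points. Then $|x'|\geq L/2$, and we rotate so that $x'$ lies on the positive $x_1$-axis. Write $x=(x_1,x_\perp)$ and
$$\xi:=t+x_1,\qquad\zeta:=t-x_1,\qquad\xi':=t'+|x'|\in[3L/2,4L].$$

Let $z=(t,x)$ be any of these marked points, so that $0\preceq z'\preceq z$. Let $\langle\cdot,\cdot\rangle$ be the Minkowski product, normalized by $\langle z,z\rangle=t^2-|x|^2$. Both $z$ and $z-z'$ lie in the closed forward cone, so $\langle z,z-z'\rangle\geq0$. Therefore
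$$|x'|\,\zeta\leq tt'-x_1|x'|=\langle z,z'\rangle\leq\langle z,z\rangle\leq4\delta^3L^2.$$
Since also $|x_\perp|^2\leq\xi\zeta$, the marked points satisfy
\begin{equation}\label{plate}
0\leq\xi-\xi'\leq cL/2,\qquad0\leq\zeta\leq8\delta^3L,\qquad|x_\perp|\lesssim\delta^{3/2}L.
\end{equation}

Define a new frame $(\tilde t,\tilde x)$ by
$$\tilde t+\tilde x_1:=\delta(\xi-\xi'),\qquad\tilde t-\tilde x_1:=\delta^{-1}\zeta,\qquad\tilde x_\perp:=x_\perp,$$
and let $Z'$ be the cylinder of radius $R':=c\delta L$ in this frame. The boost has rapidity $\log(1/\delta)$, so $\gamma(Z')\leq\delta^{-1}\gamma(Z)$. By \eqref{plate}, the marked points satisfy $|\tilde t|,|\tilde x|\leq R'/4+O(\delta^{3/2}L)$. The cubes have diameter $O(\delta^3L)$ in the new frame. Hence they all lie in $Z'_*$.

On $Z'$ we have
$$|\xi-\xi'|\leq L/9,\qquad|\zeta|\leq\delta^2L/9,\qquad|x_\perp|\leq\delta L/9.$$
Thus $Z'\subset\Omega$, and $\xi\sim L$ on $Z'$. The energy density in the new frame is
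$$\tilde e=\delta^{-2}|\partial_\xi u|^2+\delta^2|\partial_\zeta u|^2+\tfrac12|\nabla_\perp u|^2+F(u).$$
To estimate it we use the identities
$$\xi\partial_j=B_j+O_{1j}-2x_j\partial_\zeta\quad(j\geq2),\qquad2\xi\partial_\xi=S+B_1-x_\perp\cdot\nabla_\perp.$$
On $Z'$ they give, in turn,
$$|\nabla_\perp u|\lesssim L^{-1}|\Gamma u|+\delta|\partial u|,\qquad|\partial_\xi u|\lesssim L^{-1}|\Gamma u|+\delta^2|\partial u|.$$
It follows that
$$\tilde e\lesssim(\delta L)^{-2}|\Gamma u|^2+\delta^2|\partial u|^2+F(u).$$
By \eqref{shell} we conclude that
$$\Ecal(Z')\lesssim(\delta L)^{-3}\,\delta^{10}L^3\Ecal+(\delta L)^{-1}\,\delta^2L\Ecal\lesssim\delta\Ecal.$$
This completes the proof of Proposition \ref{boost}, and with it that of Theorem \ref{main}. \qed

\section{Critical and slightly supercritical equations}\label{final}

In this section $n=3$ and $H=\R$, and we use only the statement of Theorem \ref{main}. Fix $q:=\max(q_0(3),6)$ and the corresponding $r$. We need the linear Strichartz estimate \cite{gv}: on any time interval containing $t_0$,
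\begin{equation}\label{strichartz}
\|\partial v\|_{L^\infty_tL^2_x}+\|v\|_{L^4_tL^{12}_x}+\|v\|_{L^5_tL^{10}_x}\lesssim\|\partial v(t_0)\|_{L^2}+\|v_{tt}-\Delta v\|_{L^1_tL^2_x}.
\end{equation}

\begin{lemma}\label{iterate}
Let $F$ be smooth, and let $u$ be a smooth, compactly supported defocusing wave on $[0,T]\times\R^3$ with energy $E$. Suppose that, for some constant $G$,
$$|F'(u)|\leq G|u|^5,\qquad|F''(u)|\leq G|u|^4$$
at every point of $[0,T]\times\R^3$. Put $J:=(1+GE^2)^{5q/4}$. Then
\begin{align}
\|u\|_{L^4_tL^{12}_x}+\|u\|_{L^5_tL^{10}_x}&\lesssim J^{1/4}E^{1/2},\label{s-bound}\\
\|u\|_{L^\infty_{t,x}}&\leq\exp(CJ)\big(E^{1/2}+\|\partial\nabla u(0)\|_{L^2}\big),\label{sup-bound}
\end{align}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\mu:=\mu_0(1+GE^2)^{-5/4}$, where $\mu_0$ is a small absolute constant. By Theorem \ref{main} we can divide $[0,T]$ into $O(\mu^{-q})=O(J)$ intervals, on each of which $\|u\|_{L^q_tL^r_x}\leq\mu E^{1/2}$.

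We work on one such interval. Put $\vartheta:=\frac q{5(q-4)}\in(\frac15,1)$. H\"older's inequality gives
$$\|u\|_{L^5_tL^{10}_x}\leq(\mu E^{1/2})^\vartheta\|u\|_{L^4_tL^{12}_x}^{1-\vartheta}.$$
Hence, by \eqref{strichartz},
$$\|u\|_{L^4_tL^{12}_x}\lesssim E^{1/2}+G(\mu E^{1/2})^{5\vartheta}\|u\|_{L^4_tL^{12}_x}^{5-5\vartheta}.$$
Since $\mu^{5\vartheta}GE^2\leq\mu_0$, a continuity argument gives $\|u\|_{L^4_tL^{12}_x}\lesssim E^{1/2}$, and then $\|u\|_{L^5_tL^{10}_x}\lesssim\mu^{1/5}E^{1/2}$. Summing over the intervals proves \eqref{s-bound}.

On each interval we now have $G\|u\|_{L^5_tL^{10}_x}^4\lesssim\mu_0^{4/5}$. Differentiate the equation and apply \eqref{strichartz} to $\nabla u$. Since
$$\|F''(u)\nabla u\|_{L^1_tL^2_x}\leq G\|u\|_{L^5_tL^{10}_x}^4\|\nabla u\|_{L^5_tL^{10}_x},$$
the forcing term can be absorbed. So $\|\partial\nabla u(t)\|_{L^2}$ grows by at most a constant factor across each interval. The embedding $\dot H^1\cap\dot H^2(\R^3)\subset L^\infty$ now gives \eqref{sup-bound}.
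\end{proof}

Recall that for smooth $F$, smooth compactly supported data give a smooth local solution of \eqref{nlw}, which continues for as long as it stays bounded.

\begin{proof}[Proof of Corollary \ref{critical}]
For smooth compactly supported data, apply Lemma \ref{iterate} with $G=5$ in both time directions. The solution is global by \eqref{sup-bound}, and \eqref{s-bound} is the required estimate.

For general data, approximate in $\dot H^1\times L^2$ by data of this kind. The approximating solutions are uniformly bounded in $L^5_tL^{10}_x$. Applying \eqref{strichartz} to their differences, on a bounded number of intervals where these norms are small, shows that they converge in all the norms on the left of \eqref{strichartz}. The limit is the solution of \cite{ss}, and it obeys the same estimate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{super}]
Take $c_0:=\frac4{5q}$. Let $F$ be the primitive of $v^5\log^c(2+v^2)$ with $F(0)=0$. The logarithmic factor increases with $|v|$, so $vF'(v)\geq6F(v)\geq0$, and $F$ is repulsive.

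Suppose first that the data are compactly supported. Let $[0,T]$ be an interval of existence, and let $U$ be the supremum of $|u|$ on it. Lemma \ref{iterate} applies with $G\lesssim\log^c(2+U)$. Taking logarithms in \eqref{sup-bound}, we obtain
$$\log(2+U)\leq C'+C'\log^{c/c_0}(2+U),$$
where $C'$ depends on the data but not on $T$. As $c<c_0$, this bounds $U$ independently of $T$. The same holds backward in time, so $u$ is global and bounded. By \eqref{s-bound} we then have $F'(u)\in L^1_tL^2_x(\R^{1+3})$, and Duhamel's formula shows that $u$ scatters in $\dot H^1\times L^2$.

Global existence for arbitrary smooth data follows by truncation and finite speed of propagation.
\end{proof}

\section{Appendix: Proof of Lemma \ref{lacunary}}

Let $T_0$ be the given set. Given $T_j$, let $d_j$ be its diameter, divide its convex hull into $100$ equal intervals, and let $T_{j+1}$ be the part of $T_j$ in a most populated interval. By the choice of $k$, each of $T_0,\dots,T_{2M}$ has at least two elements, and $d_{j+1}\leq d_j/100$.

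For $0\leq j<2M$, one of the two extreme points of $T_j$, say $y_j$, lies at distance at least $d_j/3$ from $T_{j+1}$. Pick $s\in T_{2M}$. Then $d_j/3\leq|y_j-s|\leq d_j$, so these distances decrease by a factor of at least $20$ at each step. At least $M$ of the points $y_j$ lie on the same side of $s$, and we take $M$ of them, in order, as $s_1,\dots,s_M$. \qed

\end{document}
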